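\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}

\newcommand{\e}{\epsilon}
\renewcommand{\d}{\delta}
\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\g}{\gamma}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\sub}{\subseteq}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\twr}{twr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dist}{dist}

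\title{Tight Bounds for the Sparse Regular Approximation Lemma\\
and for Szemer\'edi's Regularity Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The sparse regular approximation lemma (SRAL) of Moshkovitz and Shapira gives an
$\e$-regular partition of a graph of density at least $p$, once a $\d$-fraction of
its edges has been modified. They showed that for small fixed $\d$ and
$\e=\poly(p)$, the number of parts needed is a tower of height $\Theta(\log 1/p)$.
We determine the tower height, up to an absolute constant factor, for all small
$\e,\d,p$, with no relation assumed between them. For $\e\le\d p$ it is
$\Theta(\d^{-2}\log 1/p)$.

The case $\d=0$ is Szemer\'edi's regularity lemma with its original notion of
regularity, for which the height was known to lie between $\Omega(\e^{-2})$ and
$O(\e^{-5})$. We improve both bounds and show that it is
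$\Theta(\e^{-9/2}/\log(1/\e))$.
\end{abstract}

\section{Introduction}

A pair $(A,B)$ of vertex sets in a graph is \emph{$\e$-regular} if
$|d(A',B')-d(A,B)|\le\e$ whenever $A'\sub A$, $B'\sub B$, $|A'|\ge\e|A|$ and
$|B'|\ge\e|B|$, where $d$ denotes edge density. An equipartition of order $k$ is
\emph{$\e$-regular} if at most $\e k^2$ ordered pairs of parts are not
$\e$-regular. By Szemer\'edi's regularity lemma~\cite{Sz} there is a least
$M(\e)$ such that, in any graph, each equipartition of order at most $1/\e$ has
an $\e$-regular equitable refinement of order at most $M(\e)$.

Write $\twr_y(x)$ for a tower of $\lfloor x\rfloor$ twos with $y$ on top, and
$\twr(x)=\twr_1(x)$. Szemer\'edi's proof gives $M(\e)\le\twr(O(\e^{-5}))$.
Gowers~\cite{Go} proved that height $\Omega(\e^{-1/16})$ is necessary, and asked
for the correct order of the height. After further work in~\cite{CF,MS16}, Fox
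and Lov\'asz~\cite{FL} raised the lower bound to $\Omega(\e^{-2})$. Their bound
is tight for a version of the lemma in which the irregularities of all pairs are
added up. For the original notion, the gap between the exponents $2$ and $5$
has, as far as we know, remained open; see~\cite{GH} for a recent account.

Moshkovitz and Shapira~\cite{MS} introduced the following relaxation, the
\emph{sparse regular approximation lemma} (SRAL), and showed that it suffices for
proving the graph removal lemma. The density of an $n$-vertex graph $G$ is
$2|E(G)|/n^2$, and $G'$ is \emph{$\d$-close} to $G$ if
$|E(G)\triangle E(G')|\le\d|E(G)|$.

\begin{definition}[\cite{MS}]
For $\e,p>0$ and $\d\ge0$, let $S(\e,\d,p)$ be the least integer with the
following property. Given a graph $G$ of density at least $p$ and an
equipartition $\P_0$ of $V(G)$ of order at most $1/\e$, some graph that is
$\d$-close to $G$ has an $\e$-regular equipartition of order at most
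$S(\e,\d,p)$ refining $\P_0$.
\end{definition}

The main results of~\cite{MS} are that for a small absolute constant $\d_0$,
\begin{equation}\label{eq:MS}
S(\e,\d,p)\le\twr_{1/\e}\big(O(\d^{-2}\log(1/p))\big)
\quad\text{and}\quad
S(p^5,\d_0,p)\ge\twr\big(\Omega(\log(1/p))\big).
\end{equation}
The lower bound was later developed into a tight lower bound for hypergraph
regularity~\cite{MS19}. For constant $p$, SRAL is a form of the regular
approximation lemma of Lov\'asz and Szegedy~\cite{LS} and R\"odl and
Schacht~\cite{RS}. In that case the upper bound is due to Conlon and
Fox~\cite{CF}, and the result of~\cite{FL} gives height $\Omega(\d^{-2})$ when
$\e\le\d$.

\subsection{A tight bound for SRAL}

We determine the tower height of $S$ as a function of all three parameters. Put
$$
h=h(\e,\d,p)=
\begin{cases}
\d^{-2}\log\big(1+\min\{1/p,\ \d/\e\}\big) & \text{if } \e\le\d,\\[3pt]
\e^{-1}\d^{-1} & \text{if } \e^3\le\d<\e,\\[3pt]
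\e^{-5/2}\d^{-1/2}\,\log(2\d/\e^4)/\log(1/\e) & \text{if } \e^4\le\d<\e^3,\\[3pt]
\e^{-9/2}/\log(1/\e) & \text{if } \d<\e^4.
\end{cases}
$$
Multiplying $\e$ or $\d$ by a constant changes $h$ by at most a constant factor.

\begin{theo}\label{theo:main}
There are absolute constants $c,C>0$ such that for all $0<\e,p\le c$ and
$0\le\d\le c$,
$$\twr(ch)\le S(\e,\d,p)\le\twr_{1/\e}(Ch).$$
The lower bound holds even if no initial partition is prescribed.
\end{theo}

The initial partition forces $S\ge\lfloor1/\e\rfloor$, so
$\log^*S=\Theta(h+\log^*(1/\e))$ throughout this range. We do not treat $\d$
between $c$ and $1$.

Theorem~\ref{theo:main} improves both bounds in~(\ref{eq:MS}). For small $\e$,
the two known lower bounds $\log(1/p)$ and $\d^{-2}$ turn out to multiply.

\begin{coro}
If $\d,p\le c$ and $\e\le\d p$, then
$S(\e,\d,p)\ge\twr(\Omega(\d^{-2}\log(1/p)))$.
\end{coro}

At the other end of the range no edge may be modified and $h$ does not depend on
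$p$. This answers Gowers's question for the original notion of regularity.

\begin{coro}
$M(\e)=\twr\big(\Theta\big(\e^{-9/2}/\log(1/\e)\big)\big)$ as $\e\to0$.
\end{coro}

\subsection{The upper bound}

As in~\cite{Tao,CF,MS}, we iterate a weak regularity lemma in the spirit of
Frieze and Kannan~\cite{FK}. This gives a chain of partitions, each
exponentially finer than the last. Earlier proofs output one member of the
chain. We combine parts from a window of $t$ consecutive members.

The following informal count explains the exponent. Between parts from
different levels, the only irregularity comes from unequal degrees into the
finer part. Spoiling an $\e$-fraction of these pairs therefore takes an
increment of about $\e^4$ in the mean square density over the window. Pairs from
the same level form only a $1/t$-fraction of all pairs, so an $\e t$-fraction of
them must be irregular to matter. This takes an increment of $t\e^5$ per level,
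or $t^2\e^5$ per window. With $t=\e^{-1/2}$, the chain need only have $\e^{-4}$
windows, that is, $\e^{-9/2}$ levels. The logarithm is gained by letting each
part draw on a random number of levels.

\subsection{The lower bound}

Like all lower bounds of this kind, ours use Gowers's hierarchy of
partitions~\cite{Go}. When $\d=\Omega(\e)$ the edge weights follow a
multiplicative random walk. This interpolates between the additive walk
of~\cite{FL} and the repeated halving of~\cite{MS}. As in~\cite{FL}, we collect
irregularity from all levels at once; here this is done by a single
antisymmetric test function. When $\d$ is much smaller than $\e$ we use a second
construction, with one ingredient for each of the two kinds of pairs above. It
borrows from~\cite{CF} the idea of perturbing only a sparse random set of pairs
at each level.

\subsection{Paper organization}

Section~\ref{sec:prelim} passes from graphs to graphons and gives the form of
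weak regularity that we need. The upper bound in Theorem~\ref{theo:main} is
proved in Section~\ref{sec:UB}. The lower bound is proved in
Section~\ref{sec:LB1} for $\d=\Omega(\e)$, and in Section~\ref{sec:LB2} for the
remaining values of $\d$.

\section{Graphons and Weak Regularity}\label{sec:prelim}

\subsection{Preliminaries}

All implicit constants are absolute, and $\e,\d,p,\eta$ are always below a
suitable absolute constant. A \emph{kernel} is a bounded measurable function on
a product of two probability spaces. A \emph{graphon} is a symmetric kernel with
values in $[0,1]$. We write $|A|$ for the measure of $A$, ignore null sets, and
regard a set of positive measure as a probability space in its own right. For a
partition $\P$, we write $|\P|$ for its order and $\P(x)$ for the part
containing $x$. A \emph{$\P$-step} kernel is one that is constant on each
product of two parts, and $U_\P$ is the $\P$-step kernel obtained by averaging
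$U$. Put
$$
\norm{U}_{A,B}=\sup_{|\phi|,|\psi|\le1}\big|\Ex_{x\in A,\,y\in B}\,U(x,y)\phi(x)\psi(y)\big|,
\qquad
\norm{U}_{\P,\Q}=\sum_{A\in\P,\,B\in\Q}|A||B|\,\norm{U}_{A,B}.
$$
We abbreviate $\norm{U}_{\P,\P}$ to $\norm{U}_\P$, and to $\norm{U}_\square$ if
$\P$ is trivial. These norms are at most $\norm{U}_1$ and do not decrease under
refinement. Splitting each part of $\P$ into at most $k$ pieces multiplies
$\norm{U}_\P$ by at most $k^2$. If $|U|\le1$ and
$C_4(U)=\Ex\,U(x,y)U(x,y')U(x',y)U(x',y')$, then the standard inequalities
$\norm{U}_\square^4\le C_4(U)\le\norm{U}_\square$ hold.

It is convenient to test regularity with weights. A kernel $U$ is
\emph{$\e$-uniform} on $A\times B$ if
$$\big|\Ex[U\phi\psi]/(\Ex\phi\,\Ex\psi)-\Ex U\big|\le\e$$
for all $\phi:A\to[0,1]$ and $\psi:B\to[0,1]$ of mean at least $\e$. By scaling,
it is enough to find a number $d$ with
\begin{equation}\label{eq:criterion}
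\big|\Ex[(U-d)\phi\psi]\big|\le\e^3/2
\quad\text{for all such $\phi,\psi$ of mean exactly $\e$.}
\end{equation}
In a graph, an $\e$-uniform pair is $\e$-regular. Conversely, an $\e$-regular
pair with at least $1/\e$ vertices on each side is $2\e$-uniform, because
weights whose sum is at least an integer $a$ form a convex combination of
indicators of sets of size at least $a$. A partition $\Z$ is \emph{$\e$-uniform}
if the products $Z\times Z'$ on which the kernel is not $\e$-uniform have total
measure at most $\e$. For a graphon $W$, splitting $\phi,\psi$ into positive and
negative parts then gives
\begin{equation}\label{eq:5e}
\norm{W-W_\Z}_\Z\le5\e.
\end{equation}

\subsection{Passing between graphs and graphons}

The three lemmas here are routine; compare~\cite{BCLSV,Go,FL}. We use the
Frieze--Kannan lemma~\cite{FK,LS}: for a graphon $U$ and $\zeta>0$, each
partition $\Z$ has a refinement $\Q$ with $|\Q|\le|\Z|2^{O(\zeta^{-2})}$ and
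$\norm{U-U_\Q}_\square\le\zeta$.

\begin{lemma}\label{lem:sample}
Let $U$ be a graphon on $\Omega$ and $\Z$ a partition with $|\Z|\le1/\eta$. Let
$x_1,\dots,x_n$ be independent points whose laws average to the measure of
$\Omega$, where $n\ge2^{\poly(1/\eta)}$. Let $\mathsf A$ be the matrix
$(U(x_i,x_j))$, or the adjacency matrix of a random graph with these edge
probabilities. With probability at least $1-\eta$, both of the following hold.
\begin{itemize}
\item Each $Z\in\Z$ contains $(|Z|\pm\eta^{10})n$ of the points.
\item Whenever $|Z|,|Z'|\ge\eta$ and $U$ is $\e$-uniform on $Z\times Z'$ with
$\e\ge\eta$, the corresponding submatrix of $\mathsf A$ is $2\e$-uniform.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\Q$ as above with $\zeta=\eta^{100}$, and put
$D=\mathsf A-(U_\Q(x_i,x_j))$. Four random indices are distinct with probability
$1-O(1/n)$, so $\Ex\,C_4(D)\le\zeta+O(1/n)$. The empirical distribution on $\Q$
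is at expected $\ell_1$-distance at most $\sqrt{|\Q|/n}$ from the true one.
Hence, with probability at least $1-\eta$, both this distance and
$\norm{D}_\square$ are at most $\eta^{20}$.

Given weights $\phi,\psi$ on the sample, define weights on $\Omega$ by giving
each part of $\Q$ the average weight of its sample points (zero if there are
none). This changes the total masses of $\phi$ and $\psi$, and the integral of
the kernel against them, by $O(\eta^{20})$. The masses relevant to the lemma are
at least $\eta^2$, and the result follows.
\end{proof}

A \emph{lift} of a graph $G$ is a graphon $W(x,y)=G(v(x),v(y))$ on a space
$\Omega$, where $v:\Omega\to V(G)$ carries the measure to the uniform one.
Partitions of $V(G)$ are pulled back to $\Omega$.

\begin{lemma}\label{lem:tograph}
Let $W$ be a lift of a graph $G$ of density $q$, and let $\P_0$ be an
equipartition of order at most $1/\e$. Suppose that a graphon $W'$ with
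$\norm{W-W'}_1\le\d q/2$ has an $(\e/10)$-uniform partition of order $k$
refining $\P_0$. Then some graph that is $\d$-close to $G$ has an $\e$-regular
equipartition of order at most $2^{\poly(k/\e)}$ refining $\P_0$.
\end{lemma}

\begin{proof}
Let $K$ be a multiple of $|\P_0|$ between $10k/\e$ and $20k/\e$. We may assume
that $n=|V(G)|\ge2^{\poly(K)}$, as otherwise singletons will do. Pass to
$\Omega\times[0,1]$ and cut each part $Z$ into slices $Z\times I$ of measure
$1/K$, with a remainder of smaller measure. Slices inherit uniformity, and the
union of the remainders has measure at most $\e/10$.

Let each vertex pick a random point of its fibre, and let $G'$ be the random
graph with edge probabilities $W'$. The expected number of changed edges is at
most $\d|E(G)|/2$. So with positive probability $G'$ is $\d$-close to $G$ and
the conclusion of Lemma~\ref{lem:sample} holds for the slices, with
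$\eta=1/(2K)$. Each part of $\P_0$ contains at most $K/|\P_0|$ slices. After
changing an $O(\eta^9)$-fraction of the vertices of each slice, we can therefore
complete the slices to an equipartition of order $K$ refining $\P_0$. Uniform
pairs of slices give $\e$-regular pairs, and at most $3\e K^2/10$ other pairs
remain.
\end{proof}

Let $S_0\le S$ be defined like $S$, but with $\P_0$ trivial.

\begin{lemma}\label{lem:tographon}
Let $\d>0$, and let $W$ be a step graphon on $k$ equal intervals of $[0,1]$ with
mean $q\ge2p$. Some graphon $W'$ with $\norm{W-W'}_1\le2\d q$ has a
$2\e$-uniform partition of order at most $S_0(\e,\d,p)$.
\end{lemma}

\begin{proof}
Let $n\to\infty$ through multiples of $k$. Identify $n$ vertices with equal
intervals, and let $G$ be a random graph with edge probabilities $W$. With high
probability $\norm{G-W}_\square=o(1)$. Take $G'$ and a partition $\Z$ from the
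definition of $S_0$. Let $\Q$ be the common refinement of $\Z$ and the $k$
intervals, and put $W'=G'_\Q$. Then
$$\norm{W'-W}_1\le\norm{G'-G}_1+|\Q|^2\norm{G-W}_\square\le\d q+o(1).$$
Testing $W'$ against weights is the same as testing $G'$ against their averages
over $\Q$. Hence $\Z$ is $2\e$-uniform for $W'$.
\end{proof}

\subsection{One-sided weak regularity and perturbation}

For a graphon $W$, let $W^\Q(x,y)$ be the mean of $W(x,\cdot)$ on $\Q(y)$. If
$\Q$ refines $\P$ and $X,Y\in\P$, put
$$\err(X,Y)=\sup_a\norm{a\cdot(W-W_\Q)}_{X,Y},$$
where $a$ ranges over the $\Q$-step kernels with values in $[0,1]$. Item (ii)
below corresponds to the strengthened weak regularity of~\cite{MS}.

\begin{lemma}\label{lem:weak}
Every partition $\P$ has a refinement $\Q$ with
$|\Q|\le|\P|2^{|\P|/\eta^2}$ such that
$$\text{\rm(i) }\ \norm{W-W^\Q}_{\P,\Q}\le\eta,\qquad\qquad
\text{\rm(ii) }\sum_{X,Y\in\P}|X||Y|\err(X,Y)\le2\eta.$$
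\end{lemma}

\begin{proof}
Start with $\Q=\P$. If (i) fails, it is witnessed by $\pm1$-valued functions
$\phi_{XY},\psi_{XY}$ for $X\in\P$, $Y\in\Q$. Split each $Y$ according to its
$|\P|$ functions $\psi_{XY}$, obtaining $\Q'$. The same functions show that
$\norm{W^{\Q'}-W^\Q}_1>\eta$, so
$\norm{W^{\Q'}}_2^2>\norm{W^\Q}_2^2+\eta^2$. This happens fewer than $\eta^{-2}$
times, which proves (i).

Since $a$ can be chosen separately on each $X\times Y$, for (ii) it suffices to
show $\norm{a(W-W_\Q)}_\P\le2\eta$ for every $a$. Put $D=W-W^\Q$. On a product
of a part of $\P$ and a part of $\Q$, the kernel $a$ depends only on $x$ and can
be absorbed into $\phi$. Thus $\norm{aD}_\P\le\eta$. Symmetrically
$\norm{aD^{\mathsf T}}_\P\le\eta$, where $D^{\mathsf T}$ is the transpose. Now
$a(W^\Q-W_\Q)$ arises from $aD^{\mathsf T}$ by averaging $y$ over the parts of
$\Q$, which does not increase the norm. Adding the two bounds gives (ii).
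\end{proof}

The next lemma is the graphon form of the perturbation step in~\cite{CF,MS}.

\begin{lemma}\label{lem:perturb}
Let $X,Y\in\P$, and let $f':X\times Y\to[0,1]$ be $\Q$-step. There is
$W':X\times Y\to[0,1]$ with $\Ex|W'-W|=\Ex|f'-W_\Q|$ and
$\norm{W'-f'}_{X,Y}\le\err(X,Y)$.
\end{lemma}

\begin{proof}
Write $f=W_\Q$. Put $W'=(f'/f)W$ where $f'<f$, put
$1-W'=\frac{1-f'}{1-f}(1-W)$ where $f'>f$, and put $W'=W$ elsewhere. The first
assertion holds on each product of parts of $\Q$. The second holds because
$W'-f'=a(W-f)$ for a $\Q$-step kernel $a$ with values in $[0,1]$.
\end{proof}

\section{Upper Bound for SRAL}\label{sec:UB}

Let $G$ have density $q\ge p$, let $\P_0$ be the given equipartition, and let
$W$ be the lift of $G$ to $\Omega=V(G)\times[0,1]$. By Lemma~\ref{lem:tograph},
after rescaling $\e$, it suffices to change some lift of $G$ by at most $\d q/2$
in $L^1$ so that it has an $\e$-uniform partition refining $\P_0$ of order at
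most $\twr_{1/\e}(O(h))$.

Put $\eta=\e^5$. Let $\Q_0$ refine $\P_0$ and have $\poly(1/\e)$ parts, each of
measure at most $\eta$. Obtain $\Q_{j+1}$ from $\Q_j$ by Lemma~\ref{lem:weak},
and write $\err_j$ for the corresponding function $\err$. Then
$|\Q_j|\le\twr_{1/\e}(O(j+1))$. Put
$$f_j=W_{\Q_j},\qquad g_j=W^{\Q_j},\qquad K_j=f_{j+1}-f_j.$$

\subsection{A shifted entropy potential: the case $\d\ge\e^3$}

We use a shift of the entropy potential of~\cite{Fox,MS}. Put $b=\e/\d$ and
$H(x)=(x+b)\ln(x+b)$. By convexity, $\Ex H(f_j)$ is nondecreasing in $j$ and
lies between $H(q)$ and $(1-q)H(0)+qH(1)$. This interval has length at most
$$\int_0^q\big(H'(1)-H'(x)\big)\,dx=\int_0^q\ln\frac{1+b}{x+b}\,dx
\le q\min\{\ln(1+\d/\e),\ 1+\ln(1/q)\}=O(\d^2qh).$$
So $\Ex H(f_{j+1})-\Ex H(f_j)\le\d^2q/100$ for some $j=O(h)$. As
$H''(x)=1/(x+b)$ and the linear term has mean zero, Taylor's formula gives
$$\Ex\,\frac{K_j^2}{f_j+f_{j+1}+b}\le\frac{\d^2q}{50}.$$
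Let $B=\{|K_j|>\e/4\}$ and $z=\Ex[|K_j|\one_B]$. Then $b|B|\le4z/\d$, so
Cauchy--Schwarz gives $z^2\le(\d^2q/50)(2q+4z/\d)$. Hence $z\le\d q/4$.

Let $f'$ equal $f_j$ on $B$ and $f_{j+1}$ elsewhere, so that
$|f'-f_j|\le\e/4$. Apply Lemma~\ref{lem:perturb} to every pair $X,Y\in\Q_j$. The
resulting graphon $W'$ satisfies $\norm{W-W'}_1=z$. By~(\ref{eq:criterion}) it
is $\e$-uniform on $X\times Y$ whenever $\err_j(X,Y)\le\e^3/4$. The other pairs
have total measure at most $8\eta/\e^3\le\e$. This completes the case
$\d\ge\e^3$.

\subsection{Heavy rectangles at many scales}

The logarithmic gain comes from the next lemma. It says that heavy rectangles of
different shapes use up essentially separate shares of the $L^2$ norm.

\begin{lemma}\label{lem:rect}
Let $K\ge0$ be a kernel on a product of atomless spaces, $\g>0$, $R\ge1$ an
integer, and $\mathcal S\subset(0,1]$ a finite geometric progression of ratio
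$4R^2$. There are sets $U_{\mu\nu}$, for $\mu,\nu\in\mathcal S$, such that the
numbers $z_{\mu\nu}=\Ex[K\one_{U_{\mu\nu}}]$ satisfy
$$\sum_{\mu,\nu}z_{\mu\nu}\le9\norm{K}_2^2/\g,$$
and each $(\mu,\nu)$ is of one of two kinds.
\begin{itemize}
\item \emph{Resolved:} $\Ex[K(1-\one_{U_{\mu\nu}})\phi\psi]\le\g\mu\nu$ for all
$[0,1]$-valued $\phi,\psi$ with $\Ex\phi\le\mu$ and $\Ex\psi\le\nu$. If $R=1$,
then moreover $U_{\mu\nu}=\emptyset$.
\item \emph{Unresolved:} $z_{\mu\nu}\ge R\g\mu\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
For each $i=(\mu,\nu)$, start with $U_i=\emptyset$. As long as possible, but at
most $R$ times, add to $U_i$ a rectangle with sides of measure at most $\mu$ and
$\nu$ that increases $\Ex[K\one_{U_i}]$ by more than $\g\mu\nu$. Let $r_i$ be
the number of rectangles added, and put $a_i=r_i\mu\nu$. Then $|U_i|\le a_i$ and
$z_i\ge\g a_i$. If $r_i=R$, then $i$ is unresolved. Otherwise it is resolved,
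since in an atomless space the extremal weights are indicators.

View $\mathcal S^2$ as a grid. If $i=(\mu,\nu)$ and $i'=(\mu',\nu')$ are at grid
distance $d\ge1$, then
$$|U_i\cap U_{i'}|\le r_ir_{i'}\min\{\mu,\mu'\}\min\{\nu,\nu'\}
\le R(2R)^{-d}\sqrt{a_ia_{i'}}\le2^{-d}\sqrt{a_ia_{i'}}.$$
The outer inequality also holds for $d=0$. Since
$\sum_{(k,l)\in\mathbb Z^2}2^{-|k|-|l|}=9$, we get
$\norm{\sum_i\one_{U_i}}_2^2\le9\sum_ia_i\le9\sum_iz_i/\g$. By Cauchy--Schwarz,
$\sum_iz_i\le3\norm{K}_2(\sum_iz_i/\g)^{1/2}$, as required.
\end{proof}

\subsection{Mixing the levels: the case $\d<\e^3$}

Put
$$R=\max\{1,\lceil\d/\e^4\rceil\},\qquad
\mathcal N=\{(4R^2)^i: i\ge0,\ (4R^2)^i\le\e^{-1/100}\},\qquad
\Lambda=|\mathcal N|,\qquad
t=\Big\lceil\frac{1}{\Lambda\sqrt{\e R}}\Big\rceil.$$
Then $\Lambda=\Theta(\log(1/\e)/\log(2R))$. If $\Lambda>1$ then
$R\le\e^{-1/200}$, and so $t\ge\e^{-0.4}$. In all cases $t\e^{-4}=O(h)$.

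Let $c_1>0$ be a small absolute constant. The sequence $\norm{f_j}_2^2$ is
nondecreasing and at most $q$. So among the first $O(h)$ levels there is a
window of $t$ steps over which it grows by at most $c_1\e^4q$. Discard the
earlier levels and renumber, so that
\begin{equation}\label{eq:window}
E:=\norm{f_t-f_0}_2^2=\sum_{j<t}\norm{K_j}_2^2\le c_1\e^4q.
\end{equation}

\paragraph{The partition.}
For $L\in\Q_t$, let $L_j$ be the part of $\Q_j$ containing $L$. Draw a quadruple
$(J,L,j,x)$ as follows. Choose $N\in\mathcal N$ uniformly, and let $J$ be a
uniformly random $N$-subset of $\{0,\dots,t-1\}$. Independently, choose
$L\in\Q_t$ with probability $|L|$. Then choose $j\in J$ and $x\in L_j$
uniformly.

The point $x$ is uniform in $\Omega$, so $W$ gives a lift of $G$ to the space of
quadruples. Partition this space into the sets $Z_{J,L}$ on which $J$ and $L$
are fixed. This partition refines $\P_0$ and has order at most $2^t|\Q_t|$.

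Below, $Z=Z_{J,L}$ and $Z'=Z_{J',L'}$ are independent random parts, chosen
according to their measure, and $N,N'$ are the sizes of $J,J'$. The product
$Z\times Z'$ consists of $NN'$ \emph{blocks} of equal measure, the block
$(j,j')$ being a copy of $L_j\times L'_{j'}$. It is \emph{diagonal} if $j=j'$.

\paragraph{The modification.}
For each $j<t$ and distinct $X,Y\in\Q_j$, apply Lemma~\ref{lem:rect} to $|K_j|$
on $X\times Y$, with $\g=\e/20$ and $\mathcal S=\e\mathcal N$. Use the transposed
sets for $Y\times X$.

Suppose $L_0\ne L_0'$. A diagonal block $(j,j)$ then has a set
$U=U_{\e N,\e N'}$ and a number $z_j=z_{\e N,\e N'}$. Call the block resolved if
$(\e N,\e N')$ is. On a resolved block let $\chi=(\one_U)_{\Q_{j+1}}$. On all
other diagonal blocks, including those with $L_0=L_0'$, let $\chi=0$. Modify
each diagonal block by Lemma~\ref{lem:perturb}, with $f'=f_{j+1}-\chi K_j$. The
other blocks are not changed. Call the resulting graphon $W'$.

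Put $z=\frac1{NN'}\sum_{j\in J\cap J'}z_j$, and $z=0$ if $L_0=L_0'$. Given $N$
and $N'$, a level belongs to $J\cap J'$ with probability $NN'/t^2$. Each pair
$(N,N')$ has probability $\Lambda^{-2}$. Hence Lemma~\ref{lem:rect}
and~(\ref{eq:window}) give
\begin{equation}\label{eq:z}
\Ex z\le\frac{9E}{\g\Lambda^2t^2}\le180RE\le180c_1R\e^4q.
\end{equation}
If $R=1$ then $W'=W$. Otherwise $R\le2\d/\e^4$, and so
$\norm{W-W'}_1\le\Ex z\le\d q/2$.

\paragraph{Uniformity.}
Define $W^*(x,y)$ on the block $(j,j')$ to be $g_{j'}(x,y)$ if $j<j'$, to be
$g_j(y,x)$ if $j>j'$, and to be $f'(x,y)$ if $j=j'$. The norm
$\norm{W'-W^*}_{Z,Z'}$ is at most the average of the norms on the blocks. Using
Lemma~\ref{lem:weak}(i) off the diagonal, and Lemmas~\ref{lem:weak}(ii)
and~\ref{lem:perturb} on it, we get
\begin{equation}\label{eq:model}
\Ex\norm{W'-W^*}_{Z,Z'}\le2\eta.
\end{equation}

Put $f^*=\max_{j<t}|f_j-f_0|$ and $g^*=\max_{j<t}|g_j-f_0|$. Let $\bar g$ be
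obtained from $f_t$ by averaging $y$ over the parts of $\Q_{t-1}$. Then
$\norm{\bar g-f_0}_2^2\le E$, and
$$\norm{g_{t-1}-\bar g}_2^2\le\norm{g_{t-1}-\bar g}_1\le\norm{W-f_t}_{\Q_{t-1}}\le2\eta.$$
Both $(f_j-f_0)$ and $(g_j-f_0)$ are martingales, so Doob's $L^2$ maximal
inequality gives
\begin{equation}\label{eq:doob}
\norm{f^*}_2^2\le4E,\qquad\norm{g^*}_2^2\le8E+16\eta.
\end{equation}
Note that $f^*$ is constant on $L\times L'$, and $g^*(x,\cdot)$ is constant on
$L'$. We claim that with probability at least $1-\e$ all of the following hold.
\begin{enumerate}
\item $L_0\ne L_0'$ and $|J\cap J'|\le2$.
\item Every diagonal block is resolved.
\item $\norm{W'-W^*}_{Z,Z'}\le\e^3/10$ and $f^*(L,L')\le\e/10$.
\item $\Ex_{x\in Z}\,g^*(x,L')^2\le\e^3/100$ and
$\Ex_{y\in Z'}\,g^*(y,L)^2\le\e^3/100$.
\end{enumerate}
Indeed, $\Pr(L_0=L_0')\le\eta$. The event $|J\cap J'|\ge3$ requires $\Lambda>1$,
and then its probability is at most $(\e^{-1/50}/t)^3\le\e^{1.1}$. An unresolved
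block makes $z\ge R\g\e^2$, which has probability $O(c_1\e)$ by~(\ref{eq:z}).
Items 3 and 4 fail with probability $O(c_1\e+\e^2)$, by~(\ref{eq:model}),
(\ref{eq:doob}) and Markov's inequality. This proves the claim.

Assume that items 1--4 hold, and let $d=f_0(L,L')$. On the block $(j,j')$,
$$|W^*(x,y)-d|\le g^*(x,L')+g^*(y,L)+f^*(L,L')+\one_{j=j'}\,(1-\chi)|K_j|(x,y).$$
Integrate this against weights $\phi,\psi$ of mean $\e$. By Cauchy--Schwarz,
each of the first two terms contributes at most
$(\e^3/100)^{1/2}\e^{1/2}\e=\e^3/10$. The third contributes at most $\e^3/10$.

On any one block, $\phi$ and $\psi$ have means at most $\e N$ and $\e N'$. Since
$K_j$ is $\Q_{j+1}$-step, we may replace $\chi$ by $\one_U$ there if we replace
$\phi,\psi$ by their averages over $\Q_{j+1}$. As the block is resolved, the
fourth term contributes at most $\g(\e N)(\e N')/(NN')=\e^3/20$ for each of at
most two diagonal blocks.

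Adding $\norm{W'-W^*}_{Z,Z'}\le\e^3/10$, we obtain~(\ref{eq:criterion}). So the
partition is $\e$-uniform, and the upper bound in Theorem~\ref{theo:main} is
proved.\qed

\section{Lower Bound for SRAL: Large $\d$}\label{sec:LB1}

Fix a large absolute constant $k_0$, and let $\X_0$ divide $[0,1]$ into $k_0$
equal intervals. Given $\X_{j-1}$ of order $k_{j-1}$, obtain $\X_j$ by dividing
each interval into $n_j=2^{\lfloor k_{j-1}^{1/10}\rfloor}$ equal
\emph{children}. The members of $\X_j$ are the \emph{cells of level $j$}. Put
$n_0=k_0$, and let $\X_{-1}$ be trivial. We have $n_j\ge k_{j-1}^3$,
$k_j\ge n_j\ge k_0^{j+1}$ and $k_j\ge\twr(j/2)$.

The following proposition is the main result of this section. The extra kernel
$F$ is needed only in Section~\ref{sec:LB2}. Put $c_2=1/(1000k_0^2)$.

\begin{prop}\label{prop:force}
Let $0<\a\le1$, $0<q\le1/8$ and $1\le r\le\a^{-2}\ln(1/(4q))$. There is an
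$\X_r$-step graphon $f$ of mean $q$ with the following property. Suppose that a
kernel $F$, a partition $\Z$ and a $\Z$-step kernel $U$ satisfy
$$r\norm{F}_{\X_{r-1}}\le10^{-4}\a q\qquad\text{and}\qquad
\norm{f+F-U}_\Z\le c_2\a q.$$
Then the set $V^*=\{x:|\Z(x)\cap\X_r(x)|\ge|\Z(x)|/(8k_0)\}$ has measure at
least $1/2$.
\end{prop}

\subsection{Construction}

Start with $f_0=q$. Given an $\X_{j-1}$-step graphon $f_{j-1}$, put
$w_j=f_{j-1}\one[f_{j-1}\le1/2]$. Identify the children of each $X\in\X_{j-1}$
with the elements of an elementary abelian $2$-group. For each $Y\in\X_{j-1}$ we
will choose a character $u_{XY}:X\to\{\pm1\}$ of this group. For fixed $X$ these
will be distinct and nontrivial. For $x\in X$ and $y\in Y$ define
$$\xi_j(x,y)=u_{XY}(x)u_{YX}(y),\qquad d_j=\a w_j\xi_j,\qquad f_j=f_{j-1}+d_j.$$
Then $0\le f_j\le\min\{1,2^jq\}$. Finally, put $f=f_r$.

Each $u_{YX}$ has mean zero. So for every $x$ and $j\le r$ we have
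$\Ex_yf_j(x,y)=q$ and $\Ex_yf_j(x,y)^2\le(1+\a^2)^jq^2\le q/4$. As
$w_j\ge f_{j-1}-2f_{j-1}^2$, it follows that $\Ex_yw_j(x,y)\ge q/2$.

\begin{claim}\label{cl:sep}
The characters can be chosen so that, for all $x,x'$ in different children of a
cell of level $j-1$,
$$\Ex_y\big[w_j(x,y)\big(1-\xi_j(x,y)\xi_j(x',y)\big)\big]\ge q/4.$$
\end{claim}

\begin{proof}
Fix $X$, put $k=k_{j-1}$, and choose the $k$ characters $u_{XY}$ independently
and uniformly. They are distinct and nontrivial with probability at least
$1-k^2/n_j\ge1-1/k$. For a nonzero group element $z$, Hoeffding's inequality
shows that $\Ex_Y[w_j(X,Y)u_{XY}(z)]>q/4$ with probability at most
$\exp(-k/(32\cdot4^j))\le\exp(-\sqrt k)$. There are fewer than $2^{k^{1/10}}$
such $z$, so some choice avoids all these events. Now take $z$ to be the
difference of the children containing $x$ and $x'$.
\end{proof}

\begin{claim}\label{cl:quasi}
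$\sum_{j\le r}j\norm{d_j}_{\X_{j-2}}\le10^{-5}\a q$.
\end{claim}

\begin{proof}
Let $A,B\in\X_{j-2}$, let $n=n_{j-1}$, and let $|\phi|,|\psi|\le1$. Summing over
the children $X$ of $A$ and $Y$ of $B$,
$$\big|\Ex_{A\times B}[d_j\phi\psi]\big|\le
\frac{\a2^jq}{n^2}\sum_{X,Y}\big|\Ex_X[\phi u_{XY}]\big|\,\big|\Ex_Y[\psi u_{YX}]\big|.$$
By Bessel's inequality, $\sum_Y(\Ex_X[\phi u_{XY}])^2\le1$ for each $X$, and
symmetrically for each $Y$. So the sum is at most $n$, by Cauchy--Schwarz. Hence
$\norm{d_j}_{\X_{j-2}}\le\a q(2/k_0)^j$, and the claim follows as $k_0$ is
large.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:force}}

Let $\Z'$ be the common refinement of $\Z$ and $\X_0$, so that
\begin{equation}\label{eq:small}
\norm{f+F-U}_{\Z'}\le\a q/1000.
\end{equation}
Choose $x,y\in[0,1]$ independently and uniformly, and $x'$ uniformly in
$\Z'(x)$. The points $x$ and $x'$ are exchangeable. Let $\ell\ge1$ be the first
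level at which they lie in different cells. We will show that
\begin{equation}\label{eq:goal}
\Pr(\ell\le r)\le1/32.
\end{equation}
This suffices. Indeed, it implies $|\Z'(x)\cap\X_r(x)|\ge|\Z'(x)|/2$ outside a
set of measure $1/16$, while $|\Z'(x)|\ge|\Z(x)|/(4k_0)$ outside a set of
measure $1/4$.

Suppose~(\ref{eq:goal}) fails, and let $R\le r$ be least with
$\Pr(\ell\le R)>1/32$. From each part of $\Z'$ take its largest intersection
with a cell of level $R-1$, and let $B$ be the union of these sets. Then
$|B|\ge\Pr(\ell\ge R)\ge31/32$. For a kernel $D$ define
$$\Theta_j(D)=\Ex\big[D(x,y)\,\one_B(y)\,\one[\ell=j]\,\big(\xi_j(x,y)-\xi_j(x',y)\big)\big],
\qquad\Theta=\sum_{j\le R}\Theta_j.$$

\paragraph{An upper estimate.}
Exchanging $x$ and $x'$ shows that $\Theta(U)=0$. Next we show that
$|\Theta(D)|\le4\norm{D}_{\Z'}$ for every $D$. Fix $Z,Z'\in\Z'$ and $x'\in Z$,
and let $x\in Z$ and $y\in Z'\cap B$ vary. Then $y$ stays in one cell $Y$ of
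level $R-1$. So for $\ell<R$ the difference $\xi_\ell(x,y)-\xi_\ell(x',y)$ does
not depend on $y$. For $\ell=R$ it equals
$(u_{XY}(x)-u_{XY}(x'))u_{YX}(y)$, where $X=\X_{R-1}(x')$. Thus the test
function is a sum of two products $\phi(x)\psi(y)$ with $|\phi|\le2$ and
$|\psi|\le1$, which proves the bound. By~(\ref{eq:small}),
\begin{equation}\label{eq:Theta}
\Theta(f+F)\le\a q/250.
\end{equation}

\paragraph{A lower estimate.}
Write $f+F=f_{j-1}+d_j+(f-f_j+F)$. If $\ell=j$ then
$f_{j-1}(x,y)=f_{j-1}(x',y)$, so $\Theta_j(f_{j-1})=0$ by exchangeability.

After averaging over $x'$, the test function of $\Theta_j$ is a product
$\phi(x)\psi(y)$ on each product of cells of level $j-1$, with $|\phi|\le2$ and
$|\psi|\le1$. Hence $|\Theta_j(D)|\le2\norm{D}_{\X_{j-1}}$. By
Claim~\ref{cl:quasi},
$$\sum_{j\le R}|\Theta_j(f-f_j+F)|\le
2\sum_{i\le r}i\norm{d_i}_{\X_{i-2}}+2r\norm{F}_{\X_{r-1}}\le3\cdot10^{-4}\a q.$$

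For the main term, Claim~\ref{cl:sep} and $0\le w_j\le f_{j-1}$ give
$$\Theta_j(d_j)\ge\a\Big(\frac q4\,\Pr(\ell=j)
-2\,\Ex\big[f_{j-1}(x,y)\,\one[y\notin B]\,\one[\ell=j]\big]\Big).$$
Expanding $f_{j-1}=q+\sum_{i<j}d_i$, the sum over $j\le R$ of the last
expectation is
$$q(1-|B|)\Pr(\ell\le R)+\sum_{i<R}\Ex\big[d_i(x,y)\,\one[y\notin B]\,\one[i<\ell\le R]\big]
\le\frac q{32}\Pr(\ell\le R)+\sum_{i<R}\norm{d_i}_\square.$$
Using Claim~\ref{cl:quasi} again, we conclude that
$$\Theta(f+F)\ge\a q\Big(\frac3{16}\cdot\frac1{32}-2\cdot10^{-5}-3\cdot10^{-4}\Big)>\frac{\a q}{200}.$$
This contradicts~(\ref{eq:Theta}).\qed

\subsection{The lower bound for $\d=\Omega(\e)$}\label{subsec:large}

Suppose $\d\ge c_3\e$, where $c_3>0$ is the absolute constant fixed in the next
section. Put
$$q=\min\{1/8,\ \max\{2p,\e/\d\}\},\qquad
\a=(2\d+10\e/q)/c_2,\qquad r=\lfloor\a^{-2}\ln(1/(4q))\rfloor.$$
Then $q\ge2p$, $\a=O(\d)$ and $r=\Omega(h)$. Take $f$ from
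Proposition~\ref{prop:force}, and apply Lemma~\ref{lem:tographon} to it to get
$W'$ and $\Z$. By~(\ref{eq:5e}),
$\norm{f-W'_\Z}_\Z\le2\d q+10\e=c_2\a q$, so the proposition applies with $F=0$.
Every part meeting $V^*$ has measure at most $8k_0/k_r$. Therefore
$$S_0(\e,\d,p)\ge|\Z|\ge k_r/(16k_0)\ge\twr(\Omega(h)).$$

\section{Lower Bound for SRAL: Small $\d$}\label{sec:LB2}

\subsection{Proof overview}

We will prove the following.

\begin{prop}\label{prop:small}
There is an absolute constant $c_3>0$ such that if $10^6\e^4\le\d\le c_3\e$,
then
$$S_0(\e/(32k_0),\d,p)\ge\twr(\Omega(h(\e,\d,p))).$$
\end{prop}

Since $S_0$ is nonincreasing in $\d$ and $h$ is insensitive to constant factors,
this gives $S_0(\e,\d,p)\ge\twr(\Omega(h))$ for all $0\le\d\le c_3\e$. Together
with Subsection~\ref{subsec:large}, it proves the lower bound in
Theorem~\ref{theo:main}.

We keep the hierarchy $(\X_j)$. Its first $r$ levels serve only to force a
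constant fraction of a typical part into a single cell of level $r$. The next
$s=\Omega(h)$ levels carry a random kernel $F$. A partition with few parts must
break up across the cells of these levels. If it does so mostly within one
window of $t$ levels, then two parts often break up at the same level, and this
is detected by sparse random rectangles. Otherwise one part often breaks up
before the end of some window and another after it. This is detected by a random
set placed at the end of that window, which makes the degrees unequal.

We first prove this for parts that are fixed before $F$ is drawn. We then show
that one outcome of $F$ works for all partitions at once.

\subsection{Construction}

\paragraph{Parameters.}
Put $r=\lfloor\e^{-1}\ln2\rfloor$ and
$$\theta=2\e,\qquad\b=\min\{\sqrt\d/\e,\ 1/20\},\qquad Q=\b/(16\theta).$$
As $\d\ge10^6\e^4$, we have $\b\ge320\theta$ and $Q\ge20$. The set of
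\emph{scales} is
$$\mathcal M=\{\b Q^i:i\ge0,\ \b Q^i<1/20\}\cup\{1/20,\,1\},$$
and its size is $\Lambda=O(\log(1/\e)/\log(2\d/\e^4))$. A \emph{random scale}
equals $\mu\in\mathcal M$ with probability $\b/(4\mu)$, and equals $0$
otherwise. These probabilities sum to less than $1$, and the mean of a random
scale is $\b\Lambda/4$. Put
$$\rho=\frac{10^8\d}{\e\b^2}=10^8\max\{\e,\,400\d/\e\},\qquad
\pi=\max\{320\theta,\,\b^2\},\qquad
t=\Big\lceil\frac{\sqrt{\e^3/\d}}{\Lambda}\Big\rceil.$$
Then $\pi\le1/400$ and $t\le\e^{-1/2}$, and $t=1$ if $\d\ge\e^3$. So
$\rho t\le1$, provided $c_3$ is small.

If $\d\ge\e^{7/2}$ then $\Lambda=O(1)$, and otherwise $\Lambda^2\le\e^3/\d$.
Hence $t^2\Lambda^2=O(1+\e^3/\d)$. Also, if $\pi\ne\b^2$ then $\rho=10^8\e$. It
follows that
\begin{equation}\label{eq:b}
\max\{\rho t^2\b^2\Lambda^2,\ \rho\pi\}\le b,\qquad\text{where } b=C_1(\e^2+\d/\e)
\end{equation}
for an absolute constant $C_1$. We choose $c_3$ so that also $b\le1/10$.

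Put $D=\lfloor10^{-6}/(\e^2b)\rfloor$ and $s=Dt$. If $\d\ge\e^3$ then
$D=\Omega(1/(\e\d))$, and otherwise $D=\Omega(\e^{-4})$. In both cases
$s=\Omega(h)$. Divide the levels $r+1,\dots,r+s$ into $D$ \emph{windows} of $t$
consecutive levels.

\paragraph{The random kernel.}
Call the cells of level $r$ \emph{roots}. The kernel $F$ is symmetric, and it
vanishes on the product of a root with itself. For each unordered pair of
distinct roots $X_0,Y_0$ and each window $w$ we define two subsets $H_w,H_w'$ of
$X_0\times Y_0$ and two signs. All random choices are independent.
\begin{itemize}
\item For each level $j\in w$ and all cells $X\sub X_0$, $Y\sub Y_0$ of level
$j-1$, make $(X,Y)$ \emph{active} with probability $\rho t$. For an active pair,
draw two random scales $\mu,\nu$. Form $X^+$ by taking each child of $X$ with
probability $\mu$, and $Y^+$ by taking each child of $Y$ with probability $\nu$.
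Let $H_w$ be the union of all the rectangles $X^+\times Y^+$.
\item Let $j$ be the last level of $w$. Put each product of cells of level $j$
into $H_w'$ with probability $\pi$.
\item Let $\sigma_w$ be uniform in $\{\pm1\}$. Let $\sigma_w'$ be uniform in
$\{\pm1\}$ with probability $\rho$, and $0$ otherwise.
\end{itemize}
On $X_0\times Y_0$, let $F$ be the truncation to $[-1/4,1/4]$ of
\begin{equation}\label{eq:sum}
10\e\sum_w\big(\sigma_w\one_{H_w}+\sigma_w'\one_{H_w'}\big).
\end{equation}
At a fixed point, the $2D$ terms are independent and symmetric.
By~(\ref{eq:b}), each is nonzero with probability at most $b$. So~(\ref{eq:sum})
and each of its subsums have variance at most $2\cdot10^{-4}$.

\paragraph{Samples.}
Fix $m=2^{\poly(1/\e)}$ large enough for Lemma~\ref{lem:sample} with
$\eta=\e/2$. A \emph{sample} is an $m$-tuple $\bx$ of points in one root. Its
\emph{shape} is the sequence of partitions of $[m]$ induced by
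$\X_r,\dots,\X_{r+s}$. The parts of these partitions are called \emph{nodes}. A
shape is \emph{complete} if its last partition consists of singletons. We give
$[m]$ the uniform probability measure.

For samples $\bx,\by$, let $\dist(\bx,\by)$ be the $L^1$ distance from the
matrix $(F(x_i,y_{i'}))$ to the set of $\e$-uniform real matrices. Put
$$\Psi(\bx,\by)=\min\{\dist(\bx,\by)/\e,\ \b^2\}.$$
If $\bx$ and $\by$ lie in different roots, the expectation of $\Psi(\bx,\by)$
over $F$ depends only on their shapes $\tau,\tau'$. Denote it by
$\overline\Psi(\tau,\tau')$.

\subsection{Two independent shapes}

\begin{lemma}\label{lem:ideal}
If $\tau,\tau'$ are independent, identically distributed complete shapes, then
$$\Ex\,\overline\Psi(\tau,\tau')\ge10^{-6}\rho\b^2=100\,\d/\e.$$
\end{lemma}

In this subsection, all sets are replaced by their traces on $[m]$ or $[m]^2$,
and are measured there. A \emph{witness} is a rectangle whose two sides have
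measure at least $\e$.

\begin{claim}\label{cl:flip}
Fix two shapes and one term $\sigma\one_H$ of~(\ref{eq:sum}), and condition on
$H$ and on $\sigma\ne0$. If $|H|\le1/2$ and $H$ contains disjoint witnesses of
total measure $a$, then $\Psi$ has conditional expectation at least
$\frac14\min\{a,\b^2\}$.
\end{claim}

\begin{proof}
The other terms are independent of this one. By Chebyshev's inequality, their
contribution to~(\ref{eq:sum}) at a given point exceeds $1/8$ in absolute value
with probability at most $1/20$. So with probability at least $1/2$, this
happens on at most a tenth of the union of the witnesses. Fix such an outcome,
and let $F^\pm$ be the matrices obtained for $\sigma=\pm1$. Then $F^+-F^-$ takes
values in $[0,20\e]$, vanishes outside $H$, and equals $20\e$ on at least nine
tenths of the union of the witnesses.

Let $U^\pm$ be $\e$-uniform matrices, and put
$z=\norm{F^+-U^+}_1+\norm{F^--U^-}_1$. The mean of $U^+-U^-$ is at most
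$10\e+z$, so its mean on each witness is at most $12\e+z$. Hence
$18\e a\le z+a(12\e+z)$, which gives $z\ge3\e a$. So $\dist\ge\e a$ for at least
one of the two signs.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ideal}]
We cut a complete shape into \emph{packets}, treating the nodes from level
$r+s-1$ up to level $r$. At a node of level $j-1$, consider its elements that
are not yet in a packet. If they have measure at least $\theta$, declare them a
packet of level $j$. The packets are disjoint and cover all but measure
$\theta$. Each packet of level $j$ lies in its own node of level $j-1$.
Moreover,
\begin{equation}\label{eq:spread}
\text{the packets of level at most $j$ together meet each node of level $j$ in
measure less than $\theta$.}
\end{equation}
Let $m_w$ be the expected total measure of the packets of $\tau$ with level in
the window $w$. Fix the first $w$ for which $m_1+\dots+m_w\ge1/4$.

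\medskip\noindent\textbf{Case 1: $m_w\ge1/4$.}
Consider only packets with level in $w$. Call a packet $P$ \emph{small} if
$|P|<320\theta$, and discard a small packet if its node has measure more than
$1/5$. At most four packets per level are discarded, with total measure at most
$1280\theta t\le1/8$. Let $M_j(\tau)$ be the measure of the remaining packets of
level $j$. Then $\sum_{j\in w}\Ex M_j\ge1/8$.

We assign a scale $\mu_P$ to each remaining packet. If $P$ is small, let
$\mu_P=1$. Otherwise let $\mu_P$ be the least scale with
$\mu_P|P|\ge16\theta$; this is at most $1/20$. The least scale is $\b$, and
consecutive scales up to $1/20$ have ratio at most $Q$. So in both cases
$$2\e\le\mu_P|P|\le\b.$$
Let $X$ be the cell corresponding to the node of $P$, and form $X^+$ with
$\mu=\mu_P$. With probability at least $1/2$,
\begin{equation}\label{eq:success}
|X^+\cap P|\ge\mu_P|P|/2\qquad\text{and}\qquad|X^+|\le1/5.
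\end{equation}
For small $P$ this is certain. Otherwise, by~(\ref{eq:spread}), $|X^+\cap P|$
has variance at most $\theta\mu_P|P|$. So the first inequality fails with
probability at most $1/4$ by Chebyshev's inequality, and the second with
probability at most $1/4$ by Markov's.

Now fix $\tau,\tau'$. Let $P$ and $P'$ be remaining packets of $\tau$ and
$\tau'$ of the same level, with cells $X$ and $Y$. Let $\mathcal E_{PP'}$ be the
event that $(X,Y)$ is active, its scales are $\mu_P$ and $\mu_{P'}$,
and~(\ref{eq:success}) holds on both sides. These events are independent, and
$$\frac{\rho t\b^2}{64\mu_P\mu_{P'}}\le\Pr(\mathcal E_{PP'})\le\frac{\rho t\b^2}{16\mu_P\mu_{P'}}.$$
Each event that occurs gives a witness inside $H_w\cap(P\times P')$. These
witnesses are disjoint, and their total measure is at least
$$\Sigma=\sum_{P,P'}\tfrac14\,\mu_P|P|\,\mu_{P'}|P'|\,\one_{\mathcal E_{PP'}}.$$
Each term is at most $\b^2/4$, and
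$$\frac{\rho t\b^2}{256}\sum_{j\in w}M_j(\tau)M_j(\tau')\le\Ex\Sigma\le\frac{\b^2}4.$$
By independence, $\Ex\Sigma^2\le\frac12\b^2\,\Ex\Sigma$.

Given $\mathcal E_{PP'}$, the rectangle $X^+\times Y^+$ has measure at most
$1/25$, and the rest of $H_w$ has expected measure at most $b\le1/10$. So
$|H_w|\le1/2$ with conditional probability at least $3/4$. Since
$\min\{\Sigma,\b^2\}\ge\Sigma-\Sigma^2/(4\b^2)$, we get
$$\Ex\big[\min\{\Sigma,\b^2\}\,\one[|H_w|\le1/2]\big]\ge
\Big(\frac34-\frac18\Big)\Ex\Sigma\ge\frac12\,\Ex\Sigma.$$
Apply Claim~\ref{cl:flip} and average over the shapes. They are independent and
have the same law, so by Cauchy--Schwarz
$$\Ex\,\overline\Psi\ge\frac{\rho t\b^2}{2048}\sum_{j\in w}(\Ex M_j)^2
\ge\frac{\rho\b^2}{2048\cdot64}\ge10^{-6}\rho\b^2.$$

\medskip\noindent\textbf{Case 2: $m_w<1/4$.}
Let $j$ be the last level of $w$, and let $A$ be the union of the packets of
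$\tau$ of level at most $j$. As $\Ex|A|\ge1/4$, we have $|A|\ge1/8$ with
probability at least $1/8$. Fix such a $\tau$. The packets of $\tau'$ of level
greater than $j$ have expected total measure at least $1/2-\theta\ge0.4$.

Each such packet $P'$ lies in a single node of level $j$. Let $A_{P'}$ be the
set of $i\in A$ with $\{i\}\times P'\sub H_w'$. Its measure has mean $\pi|A|$
and, by~(\ref{eq:spread}), variance at most $\pi\theta|A|$. So
$|A_{P'}|\ge\pi/16\ge\e$ with probability at least $1-32\theta/\pi\ge0.9$. Also
$|H_w'|\le1/2$ with probability at least $1-2\pi\ge0.9$.

The rectangles $A_{P'}\times P'$ with $|A_{P'}|\ge\pi/16$ are disjoint
witnesses. As $\pi\ge\b^2$, their total measure $a$ satisfies
$\min\{a,\b^2\}\ge\frac{\b^2}{16}\sum|P'|$, where the sum is over these $P'$.
Finally, $\sigma_w'\ne0$ with probability $\rho$. So Claim~\ref{cl:flip} gives
$$\Ex\,\overline\Psi\ge\frac18\cdot\rho\cdot\frac14\cdot\frac{\b^2}{16}\cdot0.8\cdot0.4
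\ge10^{-6}\rho\b^2.\qedhere$$
\end{proof}

\subsection{One kernel for all partitions}

A distribution on samples is \emph{spread} if each of the $m$ points has a law
with density at most $2$.

\begin{lemma}\label{lem:transfer}
There is an outcome of $F$ with the following properties.
\begin{itemize}
\item[\rm(i)] $\norm{F}_{\X_{r-1}}\le\e^2$.
\item[\rm(ii)] If $\bx,\by$ are drawn independently from any spread
distribution, and $\tau,\tau'$ are their shapes, then
$\Ex\,\Psi(\bx,\by)\ge\Ex\,\overline\Psi(\tau,\tau')-\e^4$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $r=\Omega(1/\e)$, both $n_r$ and $k_r$ are towers of height
$\Omega(1/\e)$. In particular $m,s\le\log k_r$.

Let $X,Y\in\X_{r-1}$. Random points $x,x'\in X$ and $y,y'\in Y$ lie in four
distinct roots with probability at least $1-6/n_r$. In that case the four values
of $F$ are independent and have mean zero. So the expectation of
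$C_4(F|_{X\times Y})$ is at most $6/n_r$. Hence
$\Ex\norm{F}_{\X_{r-1}}\le(6/n_r)^{1/4}$, and (i) holds with probability at
least $0.9$.

For (ii), reveal $F$ in stages $j=r+1,\dots,r+s$. Stage $j$ consists of an
independent group of choices for each unordered pair of cells of level $j-1$.
The group contains the activity of the pair, its scales and its rectangle, and,
if $j$ ends a window $w$, the trace of $H_w'$ on the pair. The signs are
included in stage $r+1$. Let $\Psi_j(\bx,\by)$ be the conditional expectation of
$\Psi(\bx,\by)$ given the stages up to $j$. Thus $\Psi_{r+s}=\Psi$, and
$\Psi_r=\overline\Psi$ for samples in different roots.

Fix $j>r$, condition on the earlier stages, and put $k=k_{j-1}$ and
$\Delta=\Psi_j-\Psi_{j-1}$. By the symmetry of the later stages,
$\Delta(\bx,\by)$ depends on each sample only through its \emph{type}, meaning
its shape and the cells of level $j$ containing its points. There are at most
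$(s+1)^{m^2}k_j^m\le\exp(k^{1/8})$ types.

Put $N=\lceil k^{1/3}\rceil$. Consider samples
$\bx^1,\dots,\bx^N,\by^1,\dots,\by^N$, no two of which meet a common cell of
level $j-1$. The $N^2$ variables $\Delta(\bx^i,\by^{i'})$ depend on disjoint
sets of groups of stage $j$. They are therefore independent, and they have mean
zero and absolute value at most $1$. By Hoeffding's inequality and a union bound
over the types, the probability that for some such family their average exceeds
$k^{-1/20}$ in absolute value is at most
$$\exp(2Nk^{1/8})\cdot2\exp(-N^2k^{-1/10}/2)\le1/k.$$
So there is an outcome of $F$ in which (i) holds and this happens at no stage.

Fix this outcome, and draw the $2N$ samples independently from a spread
distribution. Two of them meet a common cell of level $j-1$ with probability
$O(N^2m^2/k)$. Hence
$|\Ex\,\Delta(\bx,\by)|\le k^{-1/20}+O(N^2m^2/k)\le2k^{-1/20}$. Sum over $j$,
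and note that $\bx$ and $\by$ share a root with probability at most $2/k_r$. The
total error is at most $2sk_r^{-1/20}+2/k_r\le\e^4$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:small}}

Take $f$ from Proposition~\ref{prop:force} with $\a=\sqrt\e$, $q=1/8$ and our
value of $r$. Take $F$ from Lemma~\ref{lem:transfer}, and put
$$W=\tfrac14+\tfrac12f+F.$$
This is an $\X_{r+s}$-step graphon of mean at least $1/16\ge2p$. Suppose, for a
contradiction, that $S_0(\e/(32k_0),\d,p)\le\sqrt{k_{r+s}}$. Put
$\e_1=\e/(16k_0)$. By Lemma~\ref{lem:tographon}, some graphon $W'$ with
$\norm{W-W'}_1\le2\d$ has an $\e_1$-uniform partition $\Z$ with
$|\Z|\le\sqrt{k_{r+s}}$.

Let $U=2W'_\Z-\frac12$. By~(\ref{eq:5e}),
$\norm{f+2F-U}_\Z\le4\d+10\e_1\le c_2\a q$. By Lemma~\ref{lem:transfer}(i),
Proposition~\ref{prop:force} applies with $2F$ in place of $F$, and so
$|V^*|\ge1/2$. The set $V^*$ is a union of at most $8k_0|\Z|$ \emph{pieces}
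$Z\cap X$, where $Z\in\Z$, $X$ is a root, and $|Z\cap X|\ge|Z|/(8k_0)$.

Choose a piece with probability proportional to its measure, and then $m$
independent uniform points in it. Each point is uniform in $V^*$, so this is a
spread distribution on samples. Let $\bx,\by$ be two independent samples from
it. We estimate $\Ex\,\Psi(\bx,\by)$ in two ways.

The probability that two points of $\bx$ share a cell of level $r+s$ is at most
$m^2\cdot16k_0|\Z|/k_{r+s}\le1/2$. So both shapes are complete with probability
at least $1/4$, and given this they are still independent with the same law.
Lemmas~\ref{lem:ideal} and~\ref{lem:transfer} give
$$\Ex\,\Psi(\bx,\by)\ge25\,\d/\e-\e^4\ge24\,\d/\e.$$

On the other hand, with probability at least $1-4\e_1$ the two pieces come from
an $\e_1$-uniform pair of parts. In that case $W'$ is $(\e/2)$-uniform on the
product of the pieces. Apply Lemma~\ref{lem:sample} to the disjoint union of the
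two pieces, each given mass $1/2$. It shows that the matrix $(W'(x_i,y_{i'}))$
is then $\e$-uniform with probability at least $1-\e/2$. On a product of pieces,
$F$ differs from $W$ by a constant. So whenever this matrix is $\e$-uniform,
$\dist(\bx,\by)$ is at most the mean of $|W-W'|$ over the points
$(x_i,y_{i'})$. The expectation of this mean is at most
$4\norm{W-W'}_1\le8\d$. Since $\Psi\le\b^2\le\d/\e^2$, we obtain
$$\Ex\,\Psi(\bx,\by)\le(4\e_1+\e/2)\b^2+8\d/\e\le9\,\d/\e.$$
This is a contradiction. Hence
$S_0(\e/(32k_0),\d,p)>\sqrt{k_{r+s}}\ge\twr(\Omega(h))$, which completes the
proof of Proposition~\ref{prop:small} and of Theorem~\ref{theo:main}.\qed

\begin{thebibliography}{99}

\bibitem{BCLSV} C.~Borgs, J.~Chayes, L.~Lov\'asz, V.~T.~S\'os and
K.~Vesztergombi, Convergent sequences of dense graphs I, \emph{Adv. Math.} 219
(2008), 1801--1851.

\bibitem{CF} D.~Conlon and J.~Fox, Bounds for graph regularity and removal
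lemmas, \emph{Geom. Funct. Anal.} 22 (2012), 1191--1256.

\bibitem{Fox} J.~Fox, A new proof of the graph removal lemma, \emph{Ann. of
Math.} 174 (2011), 561--579.

\bibitem{FL} J.~Fox and L.~M.~Lov\'asz, A tight lower bound for Szemer\'edi's
regularity lemma, \emph{Combinatorica} 37 (2017), 911--951.

\bibitem{FK} A.~Frieze and R.~Kannan, Quick approximation to matrices and
applications, \emph{Combinatorica} 19 (1999), 175--220.

\bibitem{GH} F.~Garbe and J.~Hladk\'y, A tower lower bound for the degree
relaxation of the Regularity Lemma, \emph{Combinatorial Theory} 5(4) (2025),
\#8.

\bibitem{Go} W.~T.~Gowers, Lower bounds of tower type for Szemer\'edi's
uniformity lemma, \emph{Geom. Funct. Anal.} 7 (1997), 322--337.

\bibitem{LS} L.~Lov\'asz and B.~Szegedy, Szemer\'edi's lemma for the analyst,
\emph{Geom. Funct. Anal.} 17 (2007), 252--270.

\bibitem{MS16} G.~Moshkovitz and A.~Shapira, A short proof of Gowers' lower
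bound for the regularity lemma, \emph{Combinatorica} 36 (2016), 187--194.

\bibitem{MS} G.~Moshkovitz and A.~Shapira, A sparse regular approximation lemma,
\emph{Trans. Amer. Math. Soc.} 371 (2019), 6779--6814; arXiv:1610.02676.

\bibitem{MS19} G.~Moshkovitz and A.~Shapira, A tight bound for hypergraph
regularity, \emph{Geom. Funct. Anal.} 29 (2019), 1531--1578.

\bibitem{RS} V.~R\"odl and M.~Schacht, Regular partitions of hypergraphs:
regularity lemmas, \emph{Combin. Probab. Comput.} 16 (2007), 833--885.

\bibitem{Sz} E.~Szemer\'edi, Regular partitions of graphs, in \emph{Probl\`emes
combinatoires et th\'eorie des graphes}, Colloq. Internat. CNRS 260, Paris,
1978, 399--401.

\bibitem{Tao} T.~Tao, Szemer\'edi's regularity lemma revisited, \emph{Contrib.
Discrete Math.} 1 (2006), 8--28.

\end{thebibliography}
\end{document}
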